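\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bg}{\mathbf g}

\title[Persistence without Rate Conditions]{A Criterion for the Topological Persistence of Invariant Manifolds without Rate Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a criterion for an invariant manifold of a diffeomorphism to survive $C^1$-small perturbations as a topological manifold. It requires the derivative to be partially hyperbolic along the manifold, with the centre bundle tangent to it. This is weaker than normal hyperbolicity, and the centre bundle need not be integrable. The criterion is always sufficient. It is necessary for persistence under time-dependent perturbations whenever the dynamics on the manifold is chain recurrent. It is necessary for persistence under autonomous perturbations in dimension at least two when that dynamics preserves a volume, or is robustly transitive with a hyperbolic periodic point. We apply the result to the H\'enon map driven by the standard map.
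\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to determine which invariant manifolds survive small perturbations as topological manifolds. Let $V\subset M$ be a closed invariant submanifold of a diffeomorphism $f$. We call $V$ \emph{normally partially hyperbolic} if there is a partially hyperbolic splitting
\[
T_VM=E^s\oplus E^c\oplus E^u
\]
such that $TV$ is the sum of $E^c$, a subbundle of $E^s$ and a subbundle of $E^u$. Normal hyperbolicity is the case $E^c=TV$. In general some tangent directions may be contracted or expanded more strongly than the normal ones. We prove two results.

\begin{enumerate}
\item If $V$ is normally partially hyperbolic, then after any $C^1$-small perturbation, autonomous or not, the maximal invariant set near $V$ is homeomorphic to $V$ (Theorem \ref{th:pers}).
\item The converse holds (Theorem \ref{th:main}). For time-dependent perturbations we assume only that $f|V$ is chain recurrent. For autonomous perturbations we assume that $\dim V\ge2$ and that $f|V$ preserves a volume, or is robustly transitive with a hyperbolic periodic point. If in these cases the normal bundle is hyperbolic but the criterion fails, then an arbitrarily small perturbation makes the invariant set not even locally connected.
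\end{enumerate}

For persistence as a \emph{smooth} manifold the answer is classical. Normal hyperbolicity is sufficient \cite{Fe,HPS}, and Ma\~n\'e \cite{M1} showed that it is necessary. Capi\'nski and Zgliczy\'nski \cite{CZ} obtained $C^0$ invariant manifolds from covering relations and cone conditions. Their cone conditions, like those in \cite{BB,CZ2}, still compare the normal rates with the rates in all tangent directions.

When such rate conditions are dropped, the manifold can become nowhere differentiable \cite{KMY} or cease to be a manifold \cite{JK}. The general results in this regime give an invariant \emph{set}, which meets every normal fibre \cite{Ca,CK} and whose cohomology contains that of $V$ \cite{Fl,SC}. The set is known to be a manifold in special situations: for skew product perturbations, for hyperbolic $V$, and when $V$ carries a plaque expansive normally hyperbolic foliation \cite[Chapter 7]{HPS}. We are not aware of an earlier necessary and sufficient condition. Our results are the counterpart, for topological manifolds, of the theorems of Hirsch--Pugh--Shub and Ma\~n\'e. They also address the $C^0$ version of the question in \cite{BB} of when an invariant submanifold persists.

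In contrast to \cite{HPS}, the persistence proof uses no centre foliation. We move $V$ onto the invariant set in two steps, first along stable discs and then along unstable ones. In each step we apply, disc by disc, the contraction argument familiar from the structural stability of expanding maps \cite{Sh}. The converse follows Ma\~n\'e's strategy \cite{M2} of reading uniform estimates from periodic orbits. The idea of producing a tangency from a lack of domination goes back to \cite{PS,We}. We turn such a tangency into an isolated piece of the invariant set inside a stable manifold, and we detect this piece by a covering argument of the type used in \cite{CZ,CK}. Time-dependent perturbations were used by Franks \cite{F2} in the study of structural stability.

The result has limits. We work in the $C^1$ topology, and we do not compute the size of admissible perturbations as is done in \cite{CZ}. We do not prove the autonomous converse for every chain recurrent $f|V$.

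The paper proceeds as follows. Section \ref{sec:prel} fixes the notation. In Section \ref{sec:blocks} we define normal partial hyperbolicity and construct blocks and stable discs. Section \ref{sec:pers} contains the persistence theorem, and Section \ref{sec:conv} its converse. In Section \ref{sec:comp} we express the criterion by rate conditions and compare it with the classical one. Section \ref{sec:henon} treats a driven H\'enon map. The perturbation lemmas that we quote are stated in Section \ref{sec:tools}.

\section{Preliminaries}\label{sec:prel}

\subsection{Notation}

Throughout, $f$ is a $C^1$ diffeomorphism of a Riemannian manifold $M$. We fix a closed connected submanifold $V$ of dimension $d\geq1$ and positive codimension, with $f(V)=V$. We take $V$ smooth, since a $C^1$ submanifold becomes smooth after a $C^1$ change of coordinates. Distances between maps are measured on a fixed compact neighbourhood of $V$. We write $Nf$ for the map induced by $Df$ on the normal bundle $N=T_VM/TV$. For a linear isomorphism $A$ we set $m(A)=\|A^{-1}\|^{-1}$.

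A \emph{time-dependent perturbation} is a sequence $\bg=(g_n)_{n\in\mathbb Z}$ of diffeomorphisms close to $f$. Its orbits satisfy $w_{n+1}=g_n(w_n)$. We denote by $\Inv(\bg,U)$ the set of points $w_0$ whose full orbit lies in $U$. A constant sequence is called \emph{autonomous}. A sequence of period $q$ is identified with the diffeomorphism $(w,n)\mapsto(g_n(w),n+1)$ of $M\times\mathbb Z_q$.

\begin{definition}\label{def:pers}
We say that $V$ \emph{persists topologically} under a class of perturbations if there are a compact neighbourhood $U$ of $V$ and a $C^1$ neighbourhood $\mathcal U$ of $f$ such that $\Inv(\bg,U)$ is homeomorphic to $V$ for every $\bg$ in this class with all $g_n\in\mathcal U$.
\end{definition}

\subsection{Vector bundles and dominated splittings}

Let $A$ be a continuous automorphism of a vector bundle over a homeomorphism of a compact metric space. An invariant splitting $E\oplus F$ is \emph{$\ell$-dominated} if
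\[
\|A^\ell|E_x\|\le\tfrac12\,m(A^\ell|F_x)\quad\text{for all }x,
\]
and \emph{dominated} if this holds for some $\ell$. An invariant bundle $E$ is \emph{contracted} if $\|A^\ell|E\|\le\frac12$ for some $\ell$, and \emph{expanded} if it is contracted by $A^{-1}$. It is \emph{hyperbolic} if it is the sum of a contracted and an expanded bundle. We use the following standard facts.

\begin{itemize}
\item[(D1)] Dominated splittings persist and vary continuously under perturbation, and $\ell$-domination passes to limits \cite[Appendix B]{BDV}.
\item[(D2)] A bundle $E$ is contracted if and only if its Lyapunov exponents are negative for all ergodic measures. If $E$ is not contracted, there is an ergodic $\mu$ with $\int\log\|A^\ell|E\|\,d\mu\ge0$ for all $\ell$.
\item[(D3)] (Selgrade \cite{Se}; see also \cite{CoK}.) Over a chain transitive base there is a finest dominated splitting $E_1\oplus\dots\oplus E_k$. The projectivizations of the $E_i$ are the chain classes of the projectivized map.
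\end{itemize}
Applying (D3) to a continuous invariant subbundle $F$, we see that each of its finest bundles lies in one $E_i$. Hence
\begin{equation}\label{eq:split}
F=(F\cap E_1)\oplus\dots\oplus(F\cap E_k),
\end{equation}
and each summand is a continuous bundle. Since $V$ is connected, $f|V$ is chain transitive if it is chain recurrent.

\section{Normal partial hyperbolicity, blocks and discs}\label{sec:blocks}

In this section we state our criterion and build the objects used in the persistence proof.

\begin{definition}\label{def:nph}
The manifold $V$ is \emph{normally partially hyperbolic} if there is a dominated splitting $T_VM=E^s\oplus E^c\oplus E^u$, with $E^s$ contracted and $E^u$ expanded, such that
\[
TV=S\oplus E^c\oplus W
\]
for some continuous subbundles $S\subset E^s$ and $W\subset E^u$. Any of these bundles may be zero.
\end{definition}

The bundles $S=TV\cap E^s$ and $W=TV\cap E^u$ are invariant. In this section and the next we assume that $V$ is normally partially hyperbolic.

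\subsection{Blocks}

By \cite{Go} there are $\lambda<1$ and a metric making $E^s,E^c,E^u$ orthogonal, such that at every point
\[
\|Df|E^s\|\le\lambda\min\{1,m(Df|E^c)\},\qquad
m(Df|E^u)\ge\lambda^{-1}\max\{1,\|Df|E^c\|\}.
\]
Terms with $E^c$ are omitted if $E^c=0$. Let $N^s$ be the orthogonal complement of $S$ in $E^s$, and $N^u$ that of $W$ in $E^u$. In the splitting
\[
T_VM=S\oplus N^s\oplus E^c\oplus W\oplus N^u
\]
the only off-diagonal blocks of $Df$ are $N^s\to S$ and $N^u\to W$. Let $L$ be the diagonal part. Write $L^s$ for its restriction to $S\oplus N^s$ and $L^{cu}$ for its restriction to the other three bundles. Then
\begin{equation}\label{eq:dom}
\|L^s_x\|\le\lambda\min\{1,m(L^{cu}_x)\},
\end{equation}
and the symmetric inequality holds for $L^{-1}$ on $W\oplus N^u$. Here and in Section \ref{sec:pers}, $C$ denotes constants depending only on $\lambda$ and $\|L^{\pm1}\|$. We fix $\eta>0$ small in terms of these constants.

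Multiply the norms on $N^s$ and $N^u$ by a large number. This leaves the norms of the blocks of $L$ unchanged and makes the off-diagonal blocks smaller than $\eta$. Next replace the five bundles and the metric by close smooth approximations, keeping their names and enlarging $\lambda$ slightly. Identify a neighbourhood of $V$ with a neighbourhood of the zero section of $N^s\oplus N^u$. A point $w$ then has a base point $p(w)\in V$ and normal components $a(w)\in N^s$, $b(w)\in N^u$.

The exponential map of $V$ and metric connections on $N^s,N^u$ give a chart at each $x\in V$, with coordinates
\[
(\sigma,a,\gamma,b)\in S_x\times N^s_x\times(E^c\oplus W)_x\times N^u_x .
\]
We choose $\rho>0$, and then a neighbourhood $\mathcal U$ of $f$, so small that the following holds at distances up to a large fixed multiple of $\rho$.
\begin{itemize}
\item Changes of charts differ by $\eta$-Lipschitz maps from affine isometries which respect the five factors.
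\item In charts at $x$ and $f(x)$, each $g\in\mathcal U$ differs from $L_x$, and $g^{-1}$ from $L_x^{-1}$, by a $C\eta$-Lipschitz map.
\end{itemize}
Our \emph{block} is $D=\{|a|\le3\rho,\ |b|\le3\rho\}$. Fix a sequence $\bg$ in $\mathcal U$, and let $\eps$ be the supremum of the $C^0$ distances between $g_n^{\pm1}$ and $f^{\pm1}$. Shrinking $\mathcal U$, we may take $\eps/\rho$ as small as we please.

\begin{lemma}\label{lem:thin}
Let $(w_n)_{n_-\le n\le n_+}$ be an orbit segment in $D$. Suppose that $a(w_{n_-})=0$ or $n_-=-\infty$, and that $b(w_{n_+})=0$ or $n_+=\infty$. Then $|a(w_n)|+|b(w_n)|\le C\eps$ for all $n$.
\end{lemma}

\begin{proof}
Let $\alpha$ and $\beta$ be the suprema of $|a(w_n)|$ and $|b(w_n)|$. Since $f(V)=V$, we have
\begin{align*}
|a(w_{n+1})|&\le\lambda|a(w_n)|+C\eta(\alpha+\beta)+C\eps,\\
|b(w_n)|&\le\lambda|b(w_{n+1})|+C\eta(\alpha+\beta)+C\eps .
\end{align*}
With the conditions at the ends this gives $\alpha+\beta\le(\lambda+C\eta)(\alpha+\beta)+C\eps$.
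\end{proof}

\subsection{Stable discs}

We need two families of discs. They are distinguished by an \emph{end time} $e\in\{0,\infty\}$. For integers $n\le e$, let $Y_n$ be the set of points $w$ whose orbit, started at time $n$, stays in $D$ up to time $e$. If $e=0$ we require in addition that the orbit ends in $\{b=0\}$. We call $w\in Y_n$ \emph{thin} if this orbit stays within $\rho/100$ of $V$.

\begin{lemma}\label{lem:discs}
There is $\lambda'<1$, and for each thin $w\in Y_n$ there is a disc $F_n(w)\subset Y_n$ depending continuously on $w$, with the following properties.
\begin{enumerate}
\item In the chart at $p(w)$, the disc $F_n(w)$ is the graph of a $C\eta$-Lipschitz function $(\sigma,a)\mapsto(\gamma,b)$. It passes through $w$, and its domain is the ball of radius $\rho$ centred at $(0,a(w))$.
\item For $n<e$, the map $g_n$ sends $F_n(w)$ into $F_{n+1}(g_n(w))$ and contracts distances on it by the factor $\lambda'$. Every point within $\rho/2$ of $w$ which is sent into $F_{n+1}(g_n(w))$ belongs to $F_n(w)$.
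\item If $w'\in F_n(w)$ is thin and within $\rho/4$ of $w$, then $F_n(w)$ and $F_n(w')$ coincide within $\rho/4$ of $w'$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the usual graph transform \cite[Chapter 5]{HPS}. Translate the charts so that the orbit of $w$ is at the origin. Then $g_n(v)=Lv+R(v)$, where $R(0)=0$ and $R$ is $C\eta$-Lipschitz. Let $\varphi$ be a $1$-Lipschitz function with $\varphi(0)=0$. The preimage of its graph is given by
\[
v^{cu}=(L^{cu})^{-1}\big(\varphi(L^sv^s+R^s(v))-R^{cu}(v)\big).
\]
For $|v^s|\le\rho$ this equation has a unique solution with $|v^{cu}|\le\rho$. By \eqref{eq:dom}, the new graph has Lipschitz constant at most $\lambda\operatorname{Lip}\varphi+C\eta$. Moreover, the transform contracts the norm $\sup|\varphi(v^s)|/|v^s|$ by the factor $\lambda+C\eta$.

For $e=\infty$ we take the unique invariant sequence of graphs. For $e=0$ we use the strong stable foliation of the \emph{unperturbed} map $f|V$, tangent to the original bundle $S$ \cite[Chapter 5]{HPS}. We let $F_0(w)$ consist of the points with $b=0$ whose base point lies on the local leaf through $p(w)$, restricted to the domain in (1). The other discs are obtained by pulling back.

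In both cases (1), (2) and continuity follow from the construction. The orbits of points of $F_n(w)$ stay in $D$, so $F_n(w)\subset Y_n$. For (3), view the discs along the orbit of $w$ in the charts along the orbit of $w'$. Over balls of radius $\rho/2$ they form an invariant sequence of $1$-Lipschitz graphs. If $e=0$, the last one agrees with the disc of the orbit of $w'$. In either case uniqueness gives (3).
\end{proof}

\section{The persistence theorem}\label{sec:pers}

We first show that the flat section $\{a=0\}$ of $Y_0$ can be moved, along stable discs, onto the set of points with bounded past. Set
\[
V_n=\{w\in Y_n\mid a(w)=0\},\qquad
X=\{w\in Y_0\mid\text{the backward orbit of }w\text{ lies in }D\}.
\]
These sets are compact. By Lemma \ref{lem:thin}, the orbits of their points stay within $C\eps$ of $V$, so they are thin.

\begin{lemma}\label{lem:move}
For $e=0$ and for $e=\infty$ there is a homeomorphism from $V_0$ onto $X$ which moves points by at most $C\eps$.
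\end{lemma}

\begin{proof}
We define maps $\kappa_n:V_n\to V_{n-1}$ for $n\le0$. Let $x\in V_n$. The point $w=g_{n-1}^{-1}(x)$ is within $C\eps$ of $V$, so it is a thin point of $Y_{n-1}$. Let $\kappa_n(x)$ be the point of $F_{n-1}(w)$ with $\sigma=0$ and $a=0$ in the chart at $p(w)$. Then $\kappa_n$ is continuous, and
\begin{equation}\label{eq:kappa}
\dist\big(\kappa_n(x),g_{n-1}^{-1}(x)\big)\le C\eps .
\end{equation}

For $x\in V_0$ put $x_0=x$ and $x_{n-1}=\kappa_n(x_n)$. For $z\in X$ let $(z_n)_{n\le0}$ be its backward orbit. Let $\rho_1=\rho/C$ with $C$ large. We say that $x$ and $z$ are \emph{related} if
\[
x_n\in F_n(z_n)\quad\text{and}\quad\dist(x_n,z_n)\le\rho_1/2\qquad\text{for all }n\le0.
\]
This relation is closed in $V_0\times X$. We show that it is the graph of a bijection. By compactness the bijection is then a homeomorphism.

\emph{Each $x$ is related to exactly one $z$.} Put $y_n^j=g_{n-1}\circ\dots\circ g_{n-j}(x_{n-j})$, with $y_n^0=x_n$. By \eqref{eq:kappa}, Lemma \ref{lem:discs} and induction on $j$,
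\[
y_n^j\in F_n(x_n),\qquad\dist(y_n^j,y_n^{j+1})\le C\eps(\lambda')^j .
\]
The limits $z_n=\lim_jy^j_n$ form a backward orbit with $z_n\in F_n(x_n)$ and $\dist(x_n,z_n)\le C\eps$. Hence $z=z_0$ belongs to $X$, and by Lemma \ref{lem:discs}(3) it is related to $x$. If $z'$ is also related to $x$, then $z_n$ and $z_n'$ lie on $F_n(x_n)$, within $\rho_1$ of each other, for all $n$. Contraction along discs gives $z=z'$.

\emph{Each $z$ is related to exactly one $x$.} We work in the charts at $p(z_n)$. Let $\xi_n(\sigma)$ be the point of $F_n(z_n)$ with coordinates $\sigma$ and $a=0$. It belongs to $V_n$. By Lemma \ref{lem:discs}(2) and (3), for $|\sigma|\le\rho_1$ we can write
\[
\kappa_n(\xi_n(\sigma))=\xi_{n-1}(k_n(\sigma)).
\]
Let $A_n$ be the block of $L$ on $S$ for the step from time $n-1$ to time $n$, so that $\|A_n\|\le\lambda$. We claim that
\begin{equation}\label{eq:k}
k_n(\sigma)=A_n^{-1}\sigma+r_n(\sigma),\qquad|r_n(0)|\le C\eps,\qquad\operatorname{Lip}r_n\le C\eta .
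\end{equation}

The bound on $r_n(0)$ follows from \eqref{eq:kappa}. The $\sigma$-coordinate of $w=g_{n-1}^{-1}(\xi_n(\sigma))$ equals $A_n^{-1}\sigma$ up to a $C\eta$-Lipschitz error. The point $\xi_{n-1}(k)$, $k=k_n(\sigma)$, is determined by the condition $\Theta(p(w),p(\xi_{n-1}(k)))=0$. Here $\Theta(y,y')$ is the $S$-component of $\exp_y^{-1}y'$. The function $\Theta$ is smooth. In our fixed chart it equals $\sigma(y')-\sigma(y)$ up to an $\eta$-Lipschitz error, since $\rho$ is small. Thus $k=\sigma(w)$ up to an error which is $C\eta$-Lipschitz in $(w,k)$. This proves \eqref{eq:k}.

A point $x$ related to $z$ has $x_n=\xi_n(\sigma_n)$, where $|\sigma_n|\le\rho_1$ and $\sigma_{n-1}=k_n(\sigma_n)$. These equations can be written as
\[
\sigma_n=A_n\big(\sigma_{n-1}-r_n(\sigma_n)\big),\qquad n\le0 .
\]
The right hand side is a contraction, with factor $\lambda+C\eta$, of the ball of radius $\rho_1$ in the space of bounded sequences. Its unique fixed point has norm at most $C\eps$. Hence $x=\xi_0(\sigma_0)$ is the unique point related to $z$.
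\end{proof}

\begin{theorem}\label{th:pers}
Let $V$ be normally partially hyperbolic. Then $V$ persists topologically under time-dependent perturbations. More precisely, there are $U$, $\mathcal U$ and $K$ such that for every sequence $\bg$ in $\mathcal U$ there is a homeomorphism $h:V\to\Inv(\bg,U)$ with
\[
\dist(h(x),x)\le K\sup_nd_{C^0}(g_n,f)\qquad\text{for all }x\in V.
\]
\end{theorem}

\begin{proof}
Take $U=D$. Let $X^s$ and $X^u$ be the sets of points at time $0$ whose forward orbit, respectively backward orbit, lies in $D$. Lemma \ref{lem:move} with $e=0$ gives a homeomorphism
\[
V\longrightarrow X^u\cap\{b=0\}.
\]
With $e=\infty$ it gives a homeomorphism from $X^s\cap\{a=0\}$ onto $X^s\cap X^u$. Our assumptions are symmetric under reversal of time, which exchanges $s$ with $u$ and $a$ with $b$. Applied to the reversed sequence, the last statement gives a homeomorphism
\[
X^u\cap\{b=0\}\longrightarrow X^u\cap X^s=\Inv(\bg,D).
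\]
We take $h$ to be the composition of the two displayed maps.
\end{proof}

\section{The converse theorem}\label{sec:conv}

We work in any one of the following three settings.
\begin{itemize}
\item[(I)] The map $f|V$ is chain recurrent. We admit time-periodic perturbations of any period.
\item[(II)] The map $f|V$ preserves a smooth volume and $d\ge2$. We admit only autonomous perturbations.
\item[(III)] The map $f|V$ has a hyperbolic periodic point, $d\ge2$, and all diffeomorphisms of $V$ which are $C^1$-close to $f|V$ are transitive. We admit only autonomous perturbations.
\end{itemize}
In each case $f|V$ is chain transitive. In setting (I) we regard perturbations as maps of $M\times\mathbb Z_q$, and we keep the names $M,V,U$ for the products with $\mathbb Z_q$. Density and measures refer to the projection to the first factor. The letter $G$ always denotes an admitted perturbation with $G(V)=V$. Every small perturbation of $f|V$ extends to such a map. From now on $C$ denotes constants depending only on $f$. Labels (P1)--(P6) refer to Section \ref{sec:tools}.

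\subsection{Approximation by periodic orbits}

We call an invariant measure $\nu$ of $f|V$ \emph{approximable} if there are $G_k\to f$ in the $C^1$ topology, and periodic orbits $O_k\subset V$ of $G_k$, such that $O_k\to V$ in the Hausdorff metric and the uniform measures on $O_k$ converge to $\nu$. The periods then tend to infinity.

\begin{lemma}\label{lem:approx}
Every ergodic measure of $f|V$ is approximable. For each continuous $\psi:V\to\mathbb R$, the integrals of $\psi$ with respect to approximable measures form an interval.
\end{lemma}

\begin{proof}
Consider setting (I). By chain transitivity we can join long typical orbit segments of two ergodic measures, in any proportion, into a $\delta$-dense periodic $\delta$-pseudo-orbit. The joining pieces have length bounded in terms of $\delta$. The pseudo-orbit is an orbit of a time-periodic perturbation of size $C\delta$. Hence convex combinations of two ergodic measures are approximable. This gives both claims, because the extreme integrals of $\psi$ are attained at ergodic measures.

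In settings (II) and (III) let $\mathcal X$ be the space of volume preserving diffeomorphisms of $V$, or a small neighbourhood of $f|V$, respectively. By (P4), an ergodic measure is approximated by a saddle orbit $O$ of a nearby map in $\mathcal X$. By (P5) we may assume that the homoclinic class of $O$ is $V$. A horseshoe containing $O$ and a $\delta$-dense set of homoclinic points contains a $\delta$-dense saddle orbit whose measure is close to that of $O$. This proves the first claim.

For the second, let $c$ lie between the extreme integrals of $\psi$ over invariant measures. Let $\mu_0$ be the volume in setting (II), and the measure on a hyperbolic periodic orbit in setting (III). All nearby maps in $\mathcal X$ have an invariant measure close to $\mu_0$. Assume that $c\ge\int\psi\,d\mu_0$; the other case is symmetric.

By the first part, some map in $\mathcal X$ close to $f|V$ has a $\delta$-dense saddle orbit $O$ on which the average of $\psi$ is at least $c-\delta$. This map has an ergodic measure with integral at most $c+\delta$. By (P4), after a further perturbation which does not destroy $O$, there is a saddle orbit $O'$ with average at most $c+2\delta$.

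If $O\ne O'$, we join the two orbits in a cycle, as in \cite{ABCDW}. Using (P5) and (P6), we first connect the unstable manifold of larger dimension to the stable manifold of the other orbit. We make this intersection transverse, so that it persists. Then (P5) and (P6) give the opposite connection.

For all large $n,n'$ there is a periodic pseudo-orbit which follows the cycle and makes $n$ turns near $O$ and $n'$ turns near $O'$. It has just two jumps, located at two fixed heteroclinic points, and their sizes tend to zero. They are removed by $C^1$-small perturbations near these points. For a suitable ratio $n/n'$ we obtain a $2\delta$-dense periodic orbit with average within $3\delta$ of $c$. Letting $\delta\to0$, we obtain an approximable measure with integral $c$.
\end{proof}

\subsection{Hyperbolicity of the normal bundle}

\begin{lemma}\label{lem:normal}
Suppose that $V$ persists topologically under the admitted perturbations. Then $\Inv(G,U)=V$ for all $G$ close to $f$, and $Nf$ is hyperbolic.
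\end{lemma}

\begin{proof}
The set $\Inv(G,U)$ contains $V$ and is homeomorphic to $V$. By invariance of domain and connectedness, it equals $V$. (In setting (I) we argue at each time separately.)

Suppose that the normal return map of $G$ at a periodic orbit has an eigenvalue of modulus one. By (P1), after an arbitrarily small perturbation, $G$ is linear near the orbit, has the same normal return map, and has no tangential eigenvalue of modulus one. An eigenvector for the eigenvalue of modulus one then gives an orbit in $U\setminus V$, which is impossible. By (P1) again, there is $\eps>0$ such that, for $G$ close to $f$, all $\eps$-perturbations of the normal derivative along periodic orbits are hyperbolic. Let $\ell$ and $\alpha$ be given by (P2).

Let $N_j$ be a bundle of the finest dominated splitting of $N$. Let $\nu$ be approximable by orbits $O_k$. By (P2), the hyperbolic splittings along $O_k$ are $\ell$-dominated. A subsequence converges to a dominated splitting of $N$ over $V$, possibly trivial, and $N_j$ lies in one of its two bundles. Passing to the limit in (P2), we get
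\begin{equation}\label{eq:alt}
\int\log\|Nf^\ell|N_j\|\,d\nu\le-\alpha\qquad\text{or}\qquad\int\log\|Nf^{-\ell}|N_j\|\,d\nu\le-\alpha .
\end{equation}
The integral of $\psi=\log|\det Nf|_{N_j}|$ is negative in the first case and positive in the second. By Lemma \ref{lem:approx}, the same case occurs for all approximable measures, hence for all ergodic ones. By (D2), $N_j$ is contracted or expanded.
\end{proof}

\subsection{Creation of a tangency}

Assume that $Nf$ is hyperbolic. Then so is $NG$ for $G$ close to $f$, and we denote its splitting by $N^s\oplus N^u$. For a point $o$ of a hyperbolic periodic orbit of $G$ in $V$, we use two subspaces of $T_oM$:
\[
P=\text{the preimage of }N^u_o,\qquad Q=\text{the stable space of }o .
\]
They satisfy $P+Q=T_oM$. We show that this transversality can be destroyed when our criterion fails.

\begin{lemma}\label{lem:tang}
Suppose that $Nf$ is hyperbolic and $V$ is not normally partially hyperbolic. After replacing $f$ by $f^{-1}$ if necessary, the following holds for every small $\eps>0$. There is a map $G$, $C\eps$-close to $f$, which is linear near a hyperbolic periodic orbit $O=(o_j)\subset V$. There are a multiple $T$ of its period and linear maps
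\[
L_j:T_{o_j}M\to T_{o_{j+1}}M,\qquad\|L_j-DG(o_j)\|\le C\eps,\qquad0\le j<T,
\]
such that $\Phi=L_{T-1}\cdots L_0$ satisfies, at $o=o_0$,
\[
\Phi P+Q\ne T_oM .
\]
In settings {\rm(II)} and {\rm(III)} we have in addition $Q\cap T_oV\ne0$.
\end{lemma}

\begin{proof}
Let $\bigoplus E_i$ be the finest dominated splitting of $T_VM$. Suppose that every $E_i\not\subset TV$ is contracted or expanded. Let $E^s$ be the sum of the contracted $E_i$, let $E^u$ be the sum of the expanded ones, and let $E^c$ be the sum of the rest. By \eqref{eq:split} this splitting satisfies Definition \ref{def:nph}, contrary to our assumption.

Hence some $E=E_i\not\subset TV$ is neither contracted nor expanded. Put $F=E\cap TV$. The bundle $E/F\subset N$ is nonzero and hyperbolic. Reversing time if necessary, we assume that its stable part is nonzero. Note that $F\neq0$, since otherwise $E$ would be hyperbolic without a dominated splitting, hence contracted.

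We use the same letters for the continuations of these bundles along periodic orbits of nearby maps. All changes of derivatives made below preserve $TV$ and the bundles $E_i$, and they are realized by (P1).

\emph{An unstable eigenvalue in $E$.} If $E/F$ has a nonzero unstable part, let $(G_k,O_k)$ approximate any ergodic measure. The return map of $O_k$ then has an eigenvalue of modulus greater than one in $E$.

Otherwise $E/F$ is contracted, so $F$ is not. Let $(G_k,O_k)$ approximate a measure $\mu$ given by (D2) for $F$. Suppose that for infinitely many $k$ all $\eps$-perturbations of $DG_k|F$ along $O_k$ have spectral radius less than one. Then (P2) gives $\int\log\|Df^\ell|F\|\,d\mu\le-\alpha$, a contradiction. So for large $k$ a perturbation of size $C\eps$ produces an eigenvalue of modulus greater than one in $F$.

In both cases we fix a large $k$ and put $O=O_k$. We make $O$ hyperbolic by a further small change, and call the resulting map $G$.

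\emph{A stable direction in $TV$.} In setting (III) the orbit $O$ is not a source of $G|V$, because $G|V$ is transitive. In setting (II) the sum of the tangential exponents of $O$ is at most $C\eps$. If $O$ is a source, all these exponents lie in $(0,C\eps]$. Exponents in different $E_i$ are separated by a gap independent of $\eps$, so then $F=TV$.

By (P3), a perturbation of size $C\eps$ makes the tangential eigenvalues real, with exponents in $[-C\eps,C\eps]$. In suitable orthonormal frames the tangential derivatives along $O$ are now triangular. We multiply two of their diagonal entries by $e^{C\eps}$ and $e^{-C\eps}$, respectively, which is possible because $d\ge2$. This gives one positive and one negative exponent. As before we keep $O$ hyperbolic.

\emph{The maps $L_j$.} The return map of $O$ has disjoint spectra on the bundles $E_i$. Hence the invariant spaces $P$ and $Q$ are the sums of their intersections with the $E_i$. We have $P\cap E\neq E$, because $E/F$ has a stable part. We have $Q\cap E\ne E$, because of the unstable eigenvalue. Choose hyperplanes $H_0\supset P\cap E$ and $H_1\supset Q\cap E$ of $E_o$.

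The bundle $E$ has no dominated splitting over $V$. So by (D1), for any given $\ell$ and large $k$, the sequence $DG_k|E$ along $O_k$ has no $\ell$-dominated splitting. By (P3) it has an $\eps$-perturbation whose return map $\Pi$ has all eigenvalues of the same modulus. Apply (D3) to the dual of $\Pi$, over a one point base. It shows that $\Pi$ acts chain transitively on the hyperplanes of $E_o$.

We can therefore take $H_0$ to $H_1$ by following this perturbed sequence for several turns around $O$, inserting a rotation $\eps$-close to the identity after each turn. This defines $L_j$ on $E$. On the other bundles we put $L_j=DG(o_j)$. Then $\Phi P+Q$ lies in the sum of $H_1$ and the bundles other than $E$.
\end{proof}

\subsection{Loss of local connectedness}

The next lemma gives the topological obstruction that we use.

\begin{lemma}\label{lem:lc}
Let $\Lambda$ be a compact invariant set of a diffeomorphism, containing a hyperbolic periodic point $o$. Suppose that the return map $H$ is linear on a box $B=B^s\times B^u$ centred at $o$, where $B^s$ and $B^u$ are balls in adapted norms. Suppose that $\Lambda\cap(B^s\times\{0\})$ has a nonempty, compact, relatively open subset $Z\subset\inte B^s\times\{0\}$ with $o\notin Z$. Then $\Lambda$ is not locally connected.
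\end{lemma}

\begin{proof}
Choose a compact set $Z'\subset\inte B^s\setminus\{0\}$ with $Z\subset\inte Z'\times\{0\}$ and $\Lambda\cap(Z'\times\{0\})=Z$. By compactness, $\Lambda$ misses $\partial Z'\times H^{-n}B^u$ for large $n$. By invariance it misses $H^n(\partial Z')\times B^u$. Thus $\Lambda\cap(H^nZ'\times B^u)$ is open and closed in $\Lambda\cap B$. It contains $H^nZ$ and does not contain $o$. Since $H^nZ\to o$, no neighbourhood of $o$ in $\Lambda\cap B$ is connected.
\end{proof}

We call a set $Z$ as in Lemma \ref{lem:lc} an \emph{island}. We now create one from a tangency.

\begin{lemma}\label{lem:island}
Let $G$ be as in Lemma \ref{lem:tang}, and let $U$ be a compact neighbourhood of $V$ with $\Inv(G,U)=V$. Then there is an admitted perturbation $g$, $C\eps$-close to $f$, such that $\Inv(g,U)$ is not locally connected.
\end{lemma}

\begin{proof}
We identify neighbourhoods of the points $o_j$ with their tangent spaces, in such a way that $V$ is a linear subspace and $G=A_j:=DG(o_j)$.

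\emph{Step 1: a model.} Since $P+Q=T_oM$, we have $\dim P\ge\operatorname{codim}Q$. After an arbitrarily small change of $L_{T-1}$ we may therefore assume that $\Phi P+Q$ is a hyperplane. Then $P'=P\cap\Phi^{-1}Q$ is nonzero. Choose $y\in P'\setminus\{0\}$ and put $y_j=L_{j-1}\cdots L_0y$. Define
\[
\hat g_j(x)=A_jx+\beta\big(|x-y_j|/|y_j|\big)(L_j-A_j)x,
\]
where $\beta$ is a fixed smooth function equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. The derivative of $\hat g_j-A_j$ is bounded by $C\eps$, and near $y$ the composition $\hat g_{T-1}\circ\dots\circ\hat g_0$ equals $\Phi$.

Write points near $y$ as $x=y+s+t+a_0$. Here $t\in P'$, the vector $s$ lies in a complement of $P'$ in $P$, and $a_0\in N^s_o$. Choose $v\notin\Phi P+Q$ and a small $\varrho>0$. We add to $\hat g_{T-1}$ a bump supported near $y_{T-1}$, so that for $|s|,|t|,|a_0|\le2\varrho$ the composition becomes
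\[
x\longmapsto\Phi x+\zeta\,(|t|^2-\varrho^2)\,v .
\]
The bump is as $C^1$-small as we wish if $\zeta>0$ is small. Let $\Psi(x)$ be the class of this image modulo $Q$.

On $\{a_0=0\}$ the map $\Psi$ vanishes exactly on the sphere $s=0$, $|t|=\varrho$, and it is a submersion there. Hence for small $\tau>0$ the box
\[
\Omega=\{|s|\le2\varrho,\ |t|\le2\varrho,\ |a_0|\le\tau\}
\]
has the following two properties.
\begin{itemize}
\item On $\partial\Omega$ the map $\Psi$ vanishes only at points with $|a_0|=\tau$.
\item The set $\Omega\cap\Psi^{-1}(0)$ contains a graph $\Delta$ over the disc $|a_0|\le\tau$.
\end{itemize}
The model is now fixed.

\emph{Step 2: the perturbation.} In settings (II) and (III) choose $z\ne o$ in $Q\cap V$, close to $o$. In setting (I) take $z=o$, and replace the period $q$ by a large multiple of it. Put $z_j=G^j(z)$. For small $r>0$ define
\[
g(z_j+rx)=z_{j+1}+r\hat g_j(x)\qquad\text{for }|x-y_j|\le\tfrac12|y_j|,\quad0\le j<T,
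\]
and put $g=G$ elsewhere. These $T$ balls are disjoint and miss $O$. Call their union $\Sigma$. The map $g$ is $C\eps$-close to $f$. We transfer $\Omega$, $\Delta$, $\Psi$ and $a_0$ to a neighbourhood of $z$ by $x\mapsto z+rx$, so that $|a_0|\le\tau r$ on $\Omega$.

Given numbers $R$ and $m$, we can arrange the following.
\begin{itemize}
\item[(a)] From time $T$ on, the orbits of points of $\Omega\cap\Psi^{-1}(0)$ lie in the linear stable spaces of $O$ and never meet $\Sigma$.
\item[(b)] The first $m$ preimages of points within $Rr$ of $z$ do not lie in $\Sigma$.
\end{itemize}
In settings (II) and (III) this holds for small $r$, because $z$ is not periodic and its forward orbit converges to $O$. In setting (I), property (b) holds once $q>T+m$. For (a), note that the points in question return to the times $0,\dots,T-1$ modulo $q$ only after at least $q-T$ steps in the stable spaces. For large $q$ they are then closer to $o_j$ than $\frac12|y_j|r$.

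\emph{Step 3: points with bounded past.} Choose norms on $N^s$ and $N^u$ in which $NG|N^s$ and $NG^{-1}|N^u$ have norm at most some $\lambda<1$. Put $\lambda'=(1+\lambda)/2$. Let $a(w)$ and $b(w)$ be the two components of the normal coordinate of $w$. Fix a small $\theta>0$ and set
\[
u(w)=|a(w)|-\theta|b(w)| .
\]
Since $G$ preserves $V$, it acts on the normal coordinate as $NG$, up to an error $o(|a|+|b|)$. Hence on a sufficiently small block $D=\{|a|\le\rho,\ |b|\le\rho\}\subset U$, and for small $r$,
\[
u(g(w))\le\lambda'u(w)+K_0r\,\mathbf 1_\Sigma(w).
\]
The constant $K_0$ depends only on the model and the norms. Let $Y$ be the set of points whose backward $g$-orbit lies in $D$, and put $K=K_0/(1-\lambda')$. Summing along backward orbits and using (b), we obtain
\begin{equation}\label{eq:Y}
u\le Kr\ \text{ on }Y,\qquad u\le K(\lambda')^mr\ \text{ at points of }Y\text{ within }Rr\text{ of }z .
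\end{equation}

We choose $m$ with $K(\lambda')^m<\tau/2$. On $\Omega$ the normal coordinate is bounded by a fixed multiple of $r$. So if $\theta$ is small and $z$ is close to $o$, then $a$ is close to $a_0$ on the scale $r$, and
\begin{equation}\label{eq:face}
u\ge\tau r/2\qquad\text{on }\Omega\cap\{|a_0|=\tau r\}.
\end{equation}

We extend $\Delta$ to a disc $\tilde\Delta$ by moving each point of $\partial\Delta$ radially in the coordinate $a$, until it reaches $D^+=D\cap\{|a|=\rho\}$. The function $u$ increases along this motion. We choose $R$, depending only on $K$ and the model, so that the ball of radius $Rr$ around $z$ contains $\Omega$ and all added points with $u\le Kr$. By \eqref{eq:Y} and \eqref{eq:face}, the set $Y$ misses $\Omega\cap\{|a_0|=\tau r\}$ and $\tilde\Delta\setminus\Delta$. The choices are made in the order $\theta$, $D$, $m$, $R$, then $z$ or $q$, and finally $r$.

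\emph{Step 4: $Y$ meets $\Delta$.} For small $r$ the map $g^{-1}$ sends $D$ into $\{|b|<\rho\}$, and $D^+$ into $\{|a|>\rho\}$. Let $h$ be $g^{-1}$ followed by the radial retraction onto $D$ in the coordinate $a$. Then $h$ maps the pair $(D,D^+)$ to itself.

Let $n^s$ be the rank of $N^s$. By the Thom isomorphism, $H_{n^s}(D,D^+;\mathbb Z_2)$ has a basis consisting of one fibre of $N^s$ over each component of $V$. The map $h$ permutes this basis, because on a fibre it is close to an expanding linear isomorphism followed by the retraction. The disc $\tilde\Delta$ represents a basis element, since $a$ is close to $a_0$ on $\partial\Delta$.

Thus $h^n(\tilde\Delta)$ represents a nonzero class for every $n$. It must meet $\{a=0\}$, because the complement of this set in $D$ deformation retracts to $D^+$. If $a(h^n(w))=0$, the retraction was never used along the orbit of $w$, since $h(D^+)\subset D^+$. So the first $n$ preimages of $w$ lie in $D$. By compactness $Y$ meets $\tilde\Delta$, and by Step 3 it meets $\Delta$.

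\emph{Step 5: the island.} Put $\Lambda=\Inv(g,U)$. Since $\Inv(G,U)=V$ and $g\to G$ uniformly as $r\to0$, we have $\Lambda\subset Y$ for small $r$. Let
\[
Z_0=\Lambda\cap\Omega\cap\Psi^{-1}(0).
\]
By (a), the points of $Y\cap\Delta$ belong to $Z_0$, so $Z_0$ is nonempty. It is compact, and it lies in $\inte\Omega$ by Steps 1 and 3.

By (a), for large multiples $n$ of the period, $g^n$ maps $\inte\Omega\cap\Psi^{-1}(0)$ onto an open subset of $Q$, as close to $o$ as we wish and not containing $o$. Hence $g^n(Z_0)$ is an island, and Lemma \ref{lem:lc} applies.
\end{proof}

We can now state the main result.

\begin{theorem}\label{th:main}
In each of the settings {\rm(I)}, {\rm(II)}, {\rm(III)} the following statements are equivalent.
\begin{enumerate}
\item $V$ persists topologically under the admitted perturbations.
\item $V$ persists topologically under all time-dependent perturbations.
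\item $V$ is normally partially hyperbolic.
\end{enumerate}
Moreover, suppose that $Nf$ is hyperbolic and {\rm(3)} fails. Then for every sufficiently small compact neighbourhood $U$ of $V$ there are admitted perturbations $g$, arbitrarily $C^1$-close to $f$, for which $\Inv(g,U)$ is not locally connected.
\end{theorem}

\begin{proof}
Theorem \ref{th:pers} shows that (3) implies (2), and (2) clearly implies (1). Assume (1). By Lemma \ref{lem:normal}, $Nf$ is hyperbolic and $\Inv(G,U)=V$ for $G$ close to $f$. If (3) failed, Lemmas \ref{lem:tang} and \ref{lem:island} would give an arbitrarily small perturbation whose invariant set is not locally connected. This contradicts (1).

If $Nf$ is hyperbolic, the argument of Lemma \ref{lem:thin}, with no $\eps$ term, gives $\Inv(G,U)=V$ for small $U$ and $G$ close to $f$. The same two lemmas then prove the last statement.
\end{proof}

\begin{remark}
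Some assumption on $f|V$ is needed. Consider an attracting circle in the plane made of a saddle, its unstable manifold and a sink. Suppose that at the sink the circle is tangent to the direction of strongest contraction. It is not normally partially hyperbolic. Yet under autonomous perturbations the attractor remains the closure of the unstable manifold, which is a topological circle.
\end{remark}

\section{Comparison with the classical rate conditions}\label{sec:comp}

The classical theorem \cite{Fe,HPS} requires the normal rates to dominate the rates on all of $TV$. Our criterion asks for the same inequalities, but only on the centre bundle of the restricted map.

\begin{lemma}\label{lem:rates}
The manifold $V$ is normally partially hyperbolic if and only if the following conditions hold.
\begin{enumerate}
\item The normal bundle is hyperbolic, $N=N^s\oplus N^u$.
\item There is a dominated splitting $TV=S\oplus E^c\oplus W$, possibly trivial, with $S$ contracted and $W$ expanded.
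\item For some $\ell$, at every point,
\[
\|Nf^\ell|N^s\|\le\tfrac12\,m(Df^\ell|E^c),\qquad\|Df^\ell|E^c\|\le\tfrac12\,m(Nf^\ell|N^u).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Necessity is clear. Conversely, $T_VM/E^c$ has the hyperbolic subbundle $S\oplus W$ with hyperbolic quotient $N$, so it is hyperbolic. Its stable bundle has the subbundle $S$ with quotient $N^s$, and is therefore dominated by $E^c$.

Consider the preimage of this stable bundle in $T_VM$. By domination, a power of $Df^{-1}$ contracts the affine space of continuous complements to $E^c$ in it. The fixed point is an invariant bundle $E^s$. It contains $S$, because by the same argument $S$ is the only invariant complement to $E^c$ in $S\oplus E^c$. The bundle $E^u$ is obtained symmetrically.
\end{proof}

In many cases the restricted map has no strong bundles $S$ and $W$. Our theorem then strengthens that of Ma\~n\'e: it is enough that the perturbed invariant set be homeomorphic to $V$.

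\begin{corollary}\label{cor:cons}
Suppose that $f|V$ preserves a smooth volume and $d\ge2$. We consider autonomous perturbations.
\begin{enumerate}
\item Suppose that $f|V$ has an invariant measure with all exponents zero, or that $V$ is a sphere of even dimension. Then $V$ persists topologically if and only if it is normally hyperbolic.
\item If $d=2$, then $V$ persists topologically if and only if it is normally hyperbolic or is a hyperbolic set of $f$.
\end{enumerate}
\end{corollary}

\begin{proof}
We apply Theorem \ref{th:main}. In (1) we must have $S=W=0$. For the sphere this is because its tangent bundle has no proper nonzero subbundle, and cannot be contracted or expanded as a whole.

In (2), if $S$ or $W$ is nonzero, then $TV$ has a dominated splitting into lines. By preservation of area one line is contracted and the other is expanded, so $V$ is a hyperbolic set. Conversely, by \eqref{eq:split}, a hyperbolic set $V$ satisfies Definition \ref{def:nph} with $E^c=0$.
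\end{proof}

In higher dimensions there are other persistent manifolds. By \cite{BGHP} there is a diffeomorphism $\varphi$ of a closed $3$-manifold $V$ which is absolutely partially hyperbolic, with splitting $S\oplus E^c\oplus W$, and is not dynamically coherent. Choose $\lambda$ with
\[
\sup\|D\varphi|S\|<\lambda<\min\{1,\inf m(D\varphi|E^c)\},
\]
and put $f(x,y)=(\varphi(x),\lambda y)$ on $V\times\mathbb R$. The manifold $V\times\{0\}$ is not normally hyperbolic. It persists topologically by Theorem \ref{th:pers}, which needs no information about centre foliations.

\section{Driven H\'enon map}\label{sec:henon}

In \cite{CZ} the H\'enon map is driven by a rotation of the circle. We drive it by an area preserving diffeomorphism $\varphi$ of $\mathbb T^2$, and consider all small couplings. The uncoupled map is
\[
f(\theta,x,y)=\big(\varphi(\theta),\ 1+y-ax^2,\ bx\big),\qquad a=0.68,\quad b=0.1 .
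\]
Let $(x_-,y_-)$ be the fixed point of the H\'enon map with $x_-\approx-2.0433$. Its multipliers are $\lambda_1\approx2.8144$ and $\lambda_2\approx-0.0355$. The torus $V=\mathbb T^2\times\{(x_-,y_-)\}$ is invariant, and its normal bundle is hyperbolic.

Let $\varphi$ be the standard map
\[
\varphi(\theta_1,\theta_2)=(\theta_1+\theta_2+k\sin\theta_1,\ \theta_2+k\sin\theta_1).
\]
For $0\le k\le1$ the squares of the entries of $D\varphi$ sum to at most $7$, and $\det D\varphi=1$. Hence $\|D\varphi^{\pm1}\|\le(3+\sqrt5)/2<\lambda_1$, and $V$ is normally hyperbolic.

For $k\ge1.17$ the trace of $D\varphi(0,0)$ is $2+k>\lambda_1+\lambda_1^{-1}\approx3.1697$. So $\varphi$ has a multiplier greater than $\lambda_1$, and $V$ is not normally hyperbolic. The map $\varphi$ is not Anosov, because its action on homology is not hyperbolic. By Corollary \ref{cor:cons} and Theorem \ref{th:main}, there are arbitrarily $C^1$-small couplings for which the invariant set near $V$ is not locally connected.

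The failure of the rate conditions is not by itself responsible for this. If $\varphi$ is the linear map with matrix $\left(\begin{smallmatrix}3&1\\2&1\end{smallmatrix}\right)$, then its multiplier $2+\sqrt3$ also exceeds $\lambda_1$, but $V$ is a hyperbolic set and persists as a topological torus.

\section{Properties of periodic sequences and perturbation lemmas}\label{sec:tools}

We consider periodic sequences of linear isomorphisms of a Euclidean space of fixed dimension, with a fixed bound on the norms of the maps and their inverses. An $\eps$-perturbation is a sequence with the same period which is $\eps$-close term by term. Eigenvalues and hyperbolicity refer to the product over one period.

\smallskip\noindent\textbf{(P1) Franks' lemma} \cite{F1}. An $\eps$-perturbation of the derivative along a periodic orbit is realized by a $C^1$ perturbation of size $C\eps$. The perturbation is supported near the orbit, and the new map is linear in charts on a smaller neighbourhood of it. The construction interpolates between the map and the linear maps by bump functions. So if $V$ is linear in the charts and both preserve $V$, the new map preserves $V$ too.

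\smallskip\noindent\textbf{(P2) Robustly hyperbolic sequences} \cite[Lemma II.3]{M2}. For every $\eps>0$ there are $\ell$ and $\alpha>0$ with the following property. Suppose that a sequence $A$ has large enough period and all its $\eps$-perturbations are hyperbolic. Then its splitting $E^s\oplus E^u$ is $\ell$-dominated. Moreover, the averages over the period of $\log\|A^\ell|E^s\|$ and of $\log\|A^{-\ell}|E^u\|$ are at most $-\alpha$, whenever the bundle in question is nonzero.

\smallskip\noindent\textbf{(P3) Sequences of large period} \cite{BGV}. For every $\eps>0$ there is $\ell$ such that each sequence of large enough period has the following properties. It has an $\eps$-perturbation with real eigenvalues whose exponents are $\eps$-close to the original ones. If it has no nontrivial $\ell$-dominated splitting, it also has an $\eps$-perturbation all of whose eigenvalues have the same modulus.

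\smallskip
In the remaining statements $d\ge2$, and $\mathcal X$ is either the space of $C^1$ diffeomorphisms of $V$ preserving a given smooth volume, or an open set of transitive $C^1$ diffeomorphisms.

\smallskip\noindent\textbf{(P4) Ergodic closing lemma} \cite{M2,Ar}. Every ergodic measure of $\varphi\in\mathcal X$ is a weak limit of measures on periodic orbits of maps in $\mathcal X$ converging to $\varphi$. These orbits can be taken to be saddles. A further perturbation makes them hyperbolic, except for elliptic orbits of area preserving maps. Those are replaced by saddles of higher period in a small neighbourhood of the orbit \cite{Ne}.

\smallskip\noindent\textbf{(P5) Generic transitivity} \cite{BC}. A generic map in $\mathcal X$ is transitive, and the homoclinic class of each of its saddles is $V$.

\smallskip\noindent\textbf{(P6) Connecting lemma} \cite{Ha,WX}. Let $O$ and $O'$ be saddle orbits of a transitive map in $\mathcal X$. After an arbitrarily small perturbation in $\mathcal X$, the unstable manifold of $O$ meets the stable manifold of $O'$.

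\end{document}
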